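\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\DD}{\mathscr D}
\newcommand{\JJ}{\mathscr J}
\newcommand{\ee}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\id}{\mathrm{id}}
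\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[A quartic potential with universal free Gibbs laws]{Free Gibbs laws without convexity: a universal quartic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a single self-adjoint non-commutative polynomial $V$ of degree four such that every separable tracial von Neumann algebra embeds into the $\mathrm{II}_1$ factor generated by a free Gibbs law for $V$, that is, by a bounded solution of its Schwinger--Dyson equations. The proof combines gauge fixing, a free forward--backward stochastic equation and property~(T).

Consequently, a tuple with polynomial conjugate variables can generate a factor which is not Connes embeddable, is not solid, and fails the Haagerup property. No free Laplacian on such a factor has compact resolvent. This answers negatively the compactness question for Lipschitz conjugate variables. It also shows that the loop equations and positivity do not force a law to be a limit of matrices.

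Finally, for an open set of quartic potentials, we prove that the random matrix model restricted to suitable potential wells has large-$N$ limits containing $\mathrm{II}_1$ factors with property~(T).
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical Gibbs measures and their free counterparts}

Let $V$ be a polynomial on $\R^n$ with $e^{-V}$ integrable. The identities $\int f\,\partial_iV\,d\mu=\int\partial_if\,d\mu$ single out the probability measure proportional to $e^{-V}$. Convexity of $V$ has a strong influence on the functional inequalities satisfied by $\mu$, and none on the algebra $L^\infty(\mu)$.

In free probability these identities become the Schwinger--Dyson equations
\begin{equation}\label{SD}
\tau\bigl(p(X)\,\DD_iV(X)\bigr)=(\tau\otimes\tau)\bigl(\partial_ip(X)\bigr),
\qquad p\in\C\langle x_1,\ldots,x_n\rangle,\quad 1\leq i\leq n .
\end{equation}
Their bounded solutions are called \emph{free Gibbs laws}, as in \cite{DGS,Diez}. A basic problem is to determine which von Neumann algebras $M=W^*(X_1,\ldots,X_n)$ arise in this way.

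Under convexity, all results point to the free group factors. Guionnet and Shlyakhtenko proved the Haagerup property in a convex regime \cite{GS1}, and proved that $M\cong L(\mathbb F_n)$ when $V$ is close to the quadratic potential \cite{GS2}. The isomorphism was extended to classes of uniformly convex potentials by Dabrowski--Guionnet--Shlyakhtenko \cite{DGS} and by Jekel \cite{Jekel}. Diez \cite{Diez} recently considered tuples with Lipschitz conjugate variables, in the sense of Dabrowski \cite{Dab14}, whose Jacobian is strictly positive at the tuple itself. He showed that the free Laplacian then has compact resolvent and that $M$ embeds into $L(\mathbb F_2)$. In particular, $M$ is Connes embeddable, strongly solid and weakly exact, and it has the Haagerup and complete metric approximation properties.

Part of this resemblance persists for every polynomial potential. For $n\geq2$, the algebra $M$ is a non-$\Gamma$ factor by Dabrowski \cite{Dab10}, and it is prime and has no Cartan subalgebra by Dabrowski--Ioana \cite{DI}. One may therefore ask whether convexity is needed for the other conclusions. Jekel and Basa Landry \cite{JL} record as open the compactness of the resolvent under finite free Fisher information or Lipschitz conjugate variables, a question which Diez traces to the 2006 AIM workshop \cite{Aim}. To our knowledge, the literature contains no free Gibbs law of a polynomial potential in $n\geq2$ variables whose algebra is known not to be a free group factor.

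The closest negative result is due to N.~Brown \cite{Brown}. If $A$ generates a property (T) factor and $S$ is a semicircular tuple free from $A$, then $W^*(A+\eps S)$ does not embed into a free group factor for small $\eps$. Jung and Shlyakhtenko \cite[Remark~2.3]{JS} observed that it contains a property (T) factor. These tuples have finite free Fisher information. However, their conjugate variables are obtained as conditional expectations, and the construction gives no way to prescribe them or to bound their derivatives.

\subsection{Low temperature and the gauge-fixing argument}

Our main result, Theorem~\ref{main}, is the following.
\begin{quote}
\emph{There is a quartic polynomial $V_0$ such that, for each sufficiently large $\beta$, every separable tracial von Neumann algebra embeds into the factor generated by a free Gibbs law for $\beta V_0$.}
\end{quote}
Neither $V_0$ nor $\beta$ depends on the algebra to be embedded. Thus the Schwinger--Dyson equations of one fixed potential impose no restriction at all on subalgebras.

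The polynomial $V_0$ is a sum of Hermitian squares of quadratic relations, and it vanishes on tuples $(a,c)$ of the following form. The six entries of $a$ generate a product $\Gamma$ of two non-amenable groups. The tuple $c$ commutes with $a$ and encodes a representation of a fixed hyperbolic group with property (T). By a theorem of Chifan--Drimbe--Ioana \cite{CDI}, the factor $Q=W^*(c)$ can be made to contain any given separable tracial algebra. The rigidity argument of \cite{Brown,JS} will transfer an amplification of $Q$ into $W^*(X)$ once $X$ is close to $(a,c)$ in $L^2$. The problem is therefore to solve \eqref{SD} exactly near $(a,c)$. Matrix models cannot do this, since $Q$ need not have microstates. The potential is not uniformly convex there either, since it is constant along unitary orbits.

We look for $X=A+Y$, where $A$ has entries in $P=Q\bar\otimes L(\Gamma)$, and $Y$ is a function of a free Brownian motion which is orthogonal to $P$. We require $Y$ to lie in a slice transverse to the unitary orbit of $a$, and compensate by a determinant, following Faddeev and Popov \cite{FP}. The two commuting non-amenable groups make the Hessian uniformly positive on this slice, in the spirit of Popa's spectral gap arguments \cite{Popa2}. We then obtain $Y$ from a forward--backward equation. Such equations come from the control representation of Gibbs measures \cite{Follmer,BD}, and were used in free probability by Dabrowski \cite{Dab16}. A Riccati identity for the Malliavin derivative gives integration by parts on the slice, without any matrix approximation.

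After removing the gauge, \eqref{SD} holds up to a residual force with entries in $P$. A grading by $\Gamma$ reduces this force to a tuple in $Q$, which we can control in operator norm. The force is also the gradient of the cost of the control problem. We minimize this cost over $A$, and property (T) keeps a minimizing sequence away from the boundary of a neighbourhood of the orbit of $c$.

\subsection{Consequences and applications}

In Section~\ref{operator} we deduce that the conclusions of \cite{Diez} recalled above all fail without curvature, simultaneously and for polynomial conjugate variables. The failure of compactness is a property of the algebra, so no change of generators can remove it. The same potential also produces uncountably many non-isomorphic factors.

In Section~\ref{matrices} we turn to random matrices. The matrix bootstrap \cite{Lin,KZ} seeks to locate large-$N$ limits using only \eqref{SD} and positivity. We show that these constraints have solutions which are not limits of matrices of any kind. We then prove that factors containing property (T) subfactors do occur as limits of the matrix model restricted to suitable potential wells, for an open set of quartic potentials. We do not decide whether they occur for the unrestricted model.

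\section{Preliminaries}

\subsection{Free difference quotients and free Gibbs laws}

A tracial von Neumann algebra $N$ carries a faithful normal tracial state $\tau$. Embeddings are normal, unital and trace-preserving. We put $\ip{x}{y}=\tau(y^*x)$ and extend this inner product to tuples by summation. We write $\wh N=N\bar\otimes N^{op}$ and $\wh\tau=\tau\otimes\tau$, with
\[
(x\otimes y)(x'\otimes y')=xx'\otimes y'y,\qquad
(x\otimes y)\#z=xzy,\qquad (x\otimes y)^\dagger=y^*\otimes x^* .
\]
For $T\in M_n(\wh N)$, let $\wh{\Tr}\,T=\sum_i\wh\tau(T_{ii})$.

A derivation with values in rows over $\wh N$ is a linear map satisfying $\delta(fg)=(f\otimes1)\delta g+(1\otimes g)\delta f$. Multiplying a derivation on the right by a fixed matrix gives a derivation. An example is
\[
\ad f:=f\otimes1-1\otimes f .
\]
The free difference quotients are the derivations on polynomials with $\partial_ix_j=\delta_{ij}1\otimes1$. Every derivation satisfies $\delta(p(X))=\sum_i\partial_ip(X)\,\delta X_i$. The cyclic derivative of a monomial $p$ is $\DD_ip=\sum_{p=p_1x_ip_2}p_2p_1$.

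For $V=V^*$, the gradient of $X\mapsto\tau(V(X))$ on self-adjoint tuples is $\DD V(X)$, and $\sum_i[X_i,\DD_iV(X)]=0$. The derivative of $\DD V$ in the direction $y$ is $\JJ\DD V(X)\#y$, where $\JJ\DD V(X)=(\partial_j\DD_iV(X))_{i,j}$ is self-adjoint in $M_n(\wh N)$.

\begin{definition}
A \emph{free Gibbs realization} for $V$ is a bounded self-adjoint tuple $X$ in a tracial von Neumann algebra which satisfies \eqref{SD}. Its law is a \emph{free Gibbs law} for $V$.
\end{definition}

The conjugate variables of such a tuple are the polynomials $\DD_iV(X)$, so they are Lipschitz in the sense of \cite{Dab14}. When $n\geq2$, $W^*(X)$ is a $\mathrm{II}_1$ factor by \cite{Dab10}.

\subsection{Free Malliavin calculus with coefficients}\label{malliavin}

Let $P$ be a separable tracial von Neumann algebra, and let $S_t=(S^1_t,\ldots,S^n_t)$, $0\leq t\leq1$, be a free Brownian motion free from $P$. Put $\cN_t=P*W^*(S_s:s\leq t)$ and $\cN=\cN_1$. We denote by $E_t$ the conditional expectation onto $\cN_t$, and also the one onto $\wh{\cN_t}$. With $\mathfrak H=L^2([0,1];\C^n)$, Wick products give the chaos decomposition
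\[
L^2(\cN)=\bigoplus_{l\geq0}L^2(P)\otimes\bigl(\mathfrak H\otimes L^2(P)\bigr)^{\otimes l}.
\]
In particular, $t\mapsto E_t$ is strongly continuous on $L^2$.

The Malliavin derivative $\nabla$ is the closure of the real derivation which vanishes on $P$ and satisfies $\nabla_{s,i}S^j_t=\delta_{ij}\mathbf 1_{s<t}\,1\otimes1$. We regard $\nabla_sf$ as a row. On the $l$-th chaos, $\nabla$ cuts a tensor at each of its $l$ factors $\mathfrak H$. The following formulas of Biane--Speicher \cite[Section~5]{BS} are therefore verified on each chaos exactly as for $P=\C$. For $f\in\Dom\nabla$ and a square-integrable adapted row $K$,
\begin{gather}
\nabla_sE_tf=\mathbf 1_{s<t}E_t\nabla_sf,\qquad
f=E_0f+\int_0^1E_s[\nabla_sf]\#dS_s,\label{clark}\\
\Bigl\langle f,\int_0^1K_s\#dS_s\Bigr\rangle=\int_0^1\wh\tau(\nabla_sf\,K_s^*)\,ds.\label{duality}
\end{gather}
On $L^2(\cN)\ominus L^2(P)$, the operation $\#$ extends to a normal representation of $\wh P$, acting on the two outer factors of each chaos. It commutes with $E_t$, and
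\begin{equation}\label{module}
\nabla(T\#f)=T\,\nabla f,\qquad T\in\wh P,\quad f\in\Dom\nabla,\quad E_0f=0.
\end{equation}

Put $[f]=\operatorname{ess\,sup}_s\norm{\nabla_sf}$. For a tuple $Y$, we define $[Y]$ in the same way, using the norm of the matrix $\nabla_sY\in M_n(\wh\cN)$. The space
\[
\cL=\{f\in\cN\cap\Dom\nabla:[f]<\infty\}
\]
is an algebra on which $\nabla$ is a derivation; see \cite{CS}.

\begin{lemma}\label{BG}
If $f\in\Dom\nabla$ and $E_0f=0$, then $\norm f\leq3n[f]$. The space $\cL_0=\cL\cap\ker E_0$ is complete for $[\,\cdot\,]$, and its closed balls are closed in $L^2$.
\end{lemma}

\begin{proof}
The free Burkholder--Gundy inequality \cite[Theorem~3.2.1]{BS} gives $\norm{\int_0^1K_s\#dS^i_s}\leq2\sqrt2\sup_s\norm{K_s}_{\wh\cN}$ for simple adapted $K$. Any bounded adapted process is an $L^2$ limit of simple ones with the same bound: average over the preceding interval of a fine partition, and apply Kaplansky's theorem. The first assertion now follows from \eqref{clark}. The others hold because the graph of $\nabla$ is weakly closed and operator-norm balls are weakly compact in $L^2$.
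\end{proof}

\subsection{Property (T) and quadratic relations}\label{kazhdan}

Fix a cocompact lattice $\Lambda$ in $\mathrm{Sp}(2,1)$. It is non-elementary hyperbolic, finitely presented and residually finite, and it has property (T) \cite{BHV}.

\begin{theorem}[{Chifan--Drimbe--Ioana \cite[Theorem~A(1)]{CDI}}]\label{thmCDI}
Every separable tracial von Neumann algebra embeds into a $\mathrm{II}_1$ factor generated by a unitary representation of $\Lambda$.
\end{theorem}

We encode representations of $\Lambda$ by symmetries, that is, self-adjoint unitaries. Choose a finite set $\mathcal S\subset\Lambda$ containing $1$ such that the relations $g\cdot h=gh$, for $g,h,gh\in\mathcal S$, present $\Lambda$. Introduce $k=3+3|\mathcal S|$ self-adjoint variables $z_1,z_2,z_3$ and $z_g^{pq}$, where $g\in\mathcal S$ and $1\leq p<q\leq3$. Put $f_p=(1+z_p)/2$ and $y_g^{pq}=z_g^{pq}-f_o$, where $\{o,p,q\}=\{1,2,3\}$. Let $(r_\alpha)$ be the finite list of polynomials
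\[
f_1+f_2+f_3-1,\qquad y_g^{pq}f_o,\qquad y_g^{pq}f_p-f_qy_g^{pq},\qquad
y_g^{12}y_h^{23}+y_h^{23}y_g^{12}-y_{gh}^{13}.
\]
A \emph{solution} is a $k$-tuple of symmetries on which every $r_\alpha$ vanishes.

Solutions are the same as unital $*$-representations of $M_3(\C\Lambda)$. Indeed, for a solution the $f_p$ are orthogonal projections with sum $1$, and $v_g^{pq}=f_py_g^{pq}$ is a partial isometry from $f_q$ to $f_p$, with $y_g^{pq}=v_g^{pq}+(v_g^{pq})^*$. The last relations read $v_g^{12}v_h^{23}=v_{gh}^{13}$. Taking $g$ or $h$ equal to $1$ shows that the $v_1^{pq}$ generate matrix units $e_{pq}$, and that $v_g^{pq}=e_{pq}\otimes\pi(g)$ for a unitary $\pi(g)$ independent of $p,q$. The remaining relations say that $\pi$ is a representation. The converse is immediate.

Let $\widetilde\Lambda$ be the product of $\Lambda$ with the finite group of $3\times3$ signed permutation matrices. This group has property (T) and spans $M_3(\C\Lambda)$, and each of its elements is given by a fixed polynomial in the $k$ symmetries. Suppose that solutions $c'$ and $c$ act on the left and on the right of a Hilbert bimodule. Apply property (T) to the associated representation $\zeta\mapsto\pi'(g)\zeta\pi(g)^*$ of $\widetilde\Lambda$. We obtain an absolute constant $K_0$ such that the closed convex hull of the orbit of any $\zeta$ contains a vector $\zeta_0$ with
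\begin{equation}\label{Kaz}
c'_j\zeta_0=\zeta_0c_j\quad\text{for all }j,\qquad
\norm{\zeta-\zeta_0}^2\leq K_0^2\sum_j\norm{c'_j\zeta-\zeta c_j}^2 .
\end{equation}
Set $r_0=1/(2K_0)$ and $w(x)=(x^2-1)^2$. For a self-adjoint $k$-tuple $B$, put
\[
\dfc(B)=\sum_j\tau(w(B_j))+\sum_\alpha\norm{r_\alpha(B)}_2^2 .
\]
The next two lemmas adapt classical rigidity arguments of Connes \cite{Connes} and Popa \cite{Popa1}; see also \cite{Brown,JS}.

\begin{lemma}[Energy barrier]\label{barrier}
There is $\delta_0>0$ with the following property. Let $c$ be a solution generating a finite factor $Q$, and let $\cO_c$ be its orbit under conjugation by the unitaries of $Q$. If $B\in Q_{sa}^k$ satisfies $\dfc(B)\leq\delta_0$ and $\dist_2(B,\cO_c)\leq r_0$, then $\dist_2(B,\cO_c)\leq r_0/2$.
\end{lemma}

\begin{proof}
Otherwise, there are $Q_m,c^m,B^m$ with $\dfc(B^m)\to0$ and $\dist_2(B^m,\cO_{c^m})>r_0/2$. After conjugating, we may assume $\norm{B^m-c^m}_2\leq r_0+1/m$. Since $|x-\operatorname{sgn}x|^4\leq w(x)$, the tuple $B^m$ is at distance $o(1)$ in $L^4$ from a tuple of symmetries. In $\prod_\omega Q_m$, these symmetries define a solution $c'$ within distance $r_0$ of $c=(c^m)$.

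Applying \eqref{Kaz} to $\zeta=1$ gives a bounded $v\neq0$ with $c'_jv=vc_j$. In $Q_m$, the same inequality gives $\norm{x-\tau(x)}_2\leq K_0\norm{[c^m,x]}_2$. Thus only scalars commute with $c$ in the ultraproduct, and $v$ is a multiple of a unitary. Lifting this unitary yields $\lim_\omega\dist_2(B^m,\cO_{c^m})=0$, a contradiction.
\end{proof}

\begin{lemma}\label{intertwine}
Let $Q=W^*(c)$ and $M$ be $\mathrm{II}_1$ subfactors of a tracial von Neumann algebra $N$, where $c$ is a solution. If $\norm{Z-c}_2\leq r_0$ for some $Z\in M^k$, then $Q$ embeds into an amplification $M^t$, with $0<t<\infty$.
\end{lemma}

\begin{proof}
In the basic construction $\langle N,e_M\rangle$, we have $\norm{e_M}_{\Tr}=1$ and
\[
\sum_j\norm{[c_j,e_M]}_{\Tr}^2=2\sum_j\norm{c_j-E_Mc_j}_2^2\leq2r_0^2 .
\]
By \eqref{Kaz}, some non-zero positive square-integrable element commutes with $Q$. It has a spectral projection $f$ with $0<t=\Tr f<\infty$. The map $x\mapsto xf$ embeds $Q$ into $f\langle N,e_M\rangle f\cong M^t$.
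\end{proof}

\section{A universal quartic potential}

\subsection{The potential and the main theorem}

Let $n=k+6$, and identify $z=(x_7,\ldots,x_n)$ with the variables of Section~\ref{kazhdan}. For any $n$-tuple $X$, write $X_z=(X_7,\ldots,X_n)$. Let $\mathcal E$ be the set of pairs $(s,j)$ with $s\leq3<j\leq6$ or $s\leq6<j\leq n$. For $\kappa,\eta\in(0,1)$, define
\begin{align}
V_{\mathrm{core}}&=\sum_{s\leq6}w(x_s)-\kappa\sum_{(s,j)\in\mathcal E}[x_s,x_j]^2,\nonumber\\
V_0&=V_{\mathrm{core}}+\eta\Bigl(\sum_{j>6}w(x_j)+\kappa\sum_\alpha r_\alpha(z)^*r_\alpha(z)\Bigr).\label{potential}
\end{align}
This is a sum of Hermitian squares of degree four, and $\tau(V_0(X))\geq\eta\kappa\dfc(X_z)$.

\begin{theorem}[Universality]\label{main}
There exist $\kappa,\eta,\beta_0>0$ such that the following holds for every $\beta\geq\beta_0$. For every separable tracial von Neumann algebra $\cP$, there are a free Gibbs realization $X$ for $V=\beta V_0$, with $\norm{X_i}\leq3$, and an embedding
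\[
\cP\hookrightarrow W^*(X_1,\ldots,X_n).
\]
\end{theorem}

The proof uses four small parameters, chosen in the order $\kappa,\eta,\rho,\eps$. Each is sufficiently small in terms of the preceding ones, and $\eps$ will be a fixed multiple of $\beta^{-1/2}$. Constants denoted by $C$ depend only on the relations $r_\alpha$ and on $\kappa$. In particular, no choice depends on the algebras involved.

\subsection{The gauge slice}

Fix a separable tracial von Neumann algebra $Q$. Let
\[
\Gamma=(\mathbb Z/2\mathbb Z)^{*3}\times(\mathbb Z/2\mathbb Z)^{*3},\qquad P=Q\bar\otimes L(\Gamma),
\]
and construct $\cN$ as in Section~\ref{malliavin}. Let $a_1,a_2,a_3$ and $a_4,a_5,a_6$ be the generating symmetries of the two factors of $\Gamma$, and put $a_j=1$ for $j>6$. We call $b\in Q_{sa}^n$ \emph{admissible} if
\[
\norm{b_s-1}\leq\rho\quad(s\leq6),\qquad\norm{b_j}\leq2\quad(j>6),
\]
and we then set $A(b)=(b_ia_i)_{i\leq n}\in P_{sa}^n$.

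Let $d$ be the column with entries $d_i=\ad a_i\in\wh P$, and write $L=d^*d=L_1+L_2$, where $L_1=\sum_{s\leq3}d_s^2$. We have $d_s^2=2-2a_s\otimes a_s$, and $g\mapsto g\otimes g^{-1}$ extends to an embedding of $L(\Gamma)$ into $\wh P$. The adjacency operator of the $3$-regular tree has norm $2\sqrt2$. Hence
\[
L_1,L_2\geq6-4\sqrt2>\tfrac13 .
\]
We can therefore define a projection $\ee\in M_n(\wh P)$ and an orthogonal projection $\Pi$ on $L^2(\cN)^n$ by
\[
\ee=1-dL^{-1}d^*,\qquad \Pi y=\ee\#(y-E_0y).
\]
The range of $\Pi$ is the \emph{slice} $\{y:E_0y=0,\ \sum_s[a_s,y_s]=0\}$.

\begin{lemma}[Convexity on the slice]\label{convex}
There are $\sigma,\gamma\in(0,1/2)$, depending only on $\kappa$ and $n$, such that for every admissible $b$ the matrix $H=\JJ\DD V_{\mathrm{core}}(a_1,\ldots,a_6,b_z)$ satisfies
\[
2\gamma\,\ee\leq\sigma\,\ee H\ee\leq\ee .
\]
\end{lemma}

\begin{proof}
Each square in $V_{\mathrm{core}}$ vanishes at the given point. Thus, for $y\in L^2(\wh P)^n$,
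\[
\ip{Hy}{y}=2\sum_{s\leq6}\norm{(a_s\otimes1+1\otimes a_s)y_s}_2^2+2\kappa\Bigl(q_0+\sum_{j>6}q_j\Bigr),
\]
where
\[
q_0=\sum_{s\leq3<t\leq6}\norm{d_sy_t-d_ty_s}_2^2,\qquad
q_j=\sum_{s\leq6}\norm{d_sy_j-(\ad b_j)y_s}_2^2 .
\]
Suppose that $y=\ee y$, so that $\sum_{s\leq3}d_sy_s=-\sum_{3<t\leq6}d_ty_t$. For $s\leq3<t$, the self-adjoint operators $d_s$ and $d_t$ commute. Expanding $q_0$ gives
\[
q_0=\sum_{3<t\leq6}\ip{L_1y_t}{y_t}+\sum_{s\leq3}\ip{L_2y_s}{y_s}+2\Bigl\lVert\sum_{s\leq3}d_sy_s\Bigr\rVert_2^2\geq\frac13\sum_{s\leq6}\norm{y_s}_2^2 .
\]
For $j>6$, we then have $\frac23\norm{y_j}_2^2\leq\ip{Ly_j}{y_j}\leq2q_j+96q_0$. Hence $H$ is uniformly positive on the range of $\ee$. It is also uniformly bounded, which proves the lemma.
\end{proof}

We next introduce the grading. Give degree $1$ to the elements of $Q$, degree $g$ to $g\in\Gamma$, and degree $a_i$ to $S_t^i$. The degree of a word in these elements is the ordered product of the degrees. Let $\mathcal H_g\subset L^2(\cN)$ be the closed span of the words of degree $g$, and put
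\[
\cG=\{Y\in L^2(\cN)^n:Y_i=Y_i^*\in\mathcal H_{a_i}\text{ for all }i\}.
\]

\begin{lemma}\label{grading}
We have $L^2(\cN)=\bigoplus_g\mathcal H_g$, $P\cap\mathcal H_g=Qg$ and $(\cN\cap\mathcal H_g)\mathcal H_h\subset\mathcal H_{gh}$. The maps $E_t$ and $\Pi$ preserve $\cG$, and $\DD V_0(X)\in\cG$ for every bounded $X\in\cG$.
\end{lemma}

\begin{proof}
The trace of a word is a sum over non-crossing pairings of its semicircular letters. An innermost pair $S_t^i\,qg\,S_{t'}^j$ contributes the factor $\delta_{ij}\min(t,t')\tau(qg)$. If this factor is non-zero, the subword has degree $1$, and deleting it does not change the total degree. By induction, words of degree different from $1$ have trace zero. This gives the orthogonal decomposition. The product rule follows by approximating one factor at a time. Each $L^2(\cN_t)$ is spanned by words, which gives the assertions on $P$ and $E_t$.

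For $Y\in\cG$, the element $d^*\#Y=\sum_s[a_s,Y_s]$ has degree $1$. The action of $L$ preserves $\mathcal H_1\cap\ker E_0$, and hence so does that of $L^{-1}$. Moreover, $d_s$ maps $\mathcal H_1$ into $\mathcal H_{a_s}$. Since the entries of $\ee$ are fixed by $\dagger$, it follows that $\Pi$ preserves $\cG$. Finally, every monomial of $V_0$ has degree $1$ when $x_i$ has degree $a_i$. Its $i$-th cyclic derivative therefore has degree $a_i^{-1}=a_i$.
\end{proof}

Let $\cX$ be the convex set of $X\in\cN_{sa}^n$ with $\norm{X_i}<3$ for all $i$ and $\norm{X_s-a_s}<1/100$ for $s\leq6$. For $X\in\cX$, let $D$ be the column $(\ad X_i)_i$, and put $\Xi=d^*D$. Then $\norm{\Xi-L}\leq24/100$ and $\norm{L^{-1}}\leq3/2$. We define a row $J$ and the \emph{Faddeev--Popov term} $\Theta$ by
\[
J=\Xi^{-1}d^*,\qquad\Theta(X)=-\wh\tau\bigl(\log(L^{-1}\Xi)\bigr),
\]
where the logarithm is given by its power series at $1$.

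\begin{lemma}\label{ghost}
The function $\Theta$ is real-valued, and its gradient $\Theta'(X)\in\cN_{sa}^n$ satisfies
\begin{equation}\label{ghostgrad}
\sum_i\tau\bigl(q_i\Theta'_i(X)\bigr)=-\sum_i\wh\tau\bigl((\ad q_i)J_i\bigr),\qquad q\in\cN^n .
\end{equation}
The map $\Theta'$ is bounded by $C$ in operator norm and is $C$-Lipschitz in $L^2$. It sends $\cX\cap P^n$ into $P^n$ and $\cX\cap\cG$ into $\cG$. If $X\in\cX\cap\cL^n$, then $\Theta'(X)\in\cL^n$ and $\nabla\Theta'(X)=\Theta''\,\nabla X$ for a self-adjoint $\Theta''\in M_n(\wh\cN)$ with $\norm{\Theta''}\leq C$.
\end{lemma}

\begin{proof}
Let $\ell_m$ be the Taylor polynomials of $\log(1+x)$. Choose real polynomials $p_m$ with $p_m(L)\to L^{-1}$ in norm and $\norm{p_m(L)}\leq2$. Put $T_m=p_m(L)(\Xi-L)$ and $\Theta_m=-\wh\tau(\ell_m(T_m))$. We have $\norm{T_m}\leq1/2$, and $\Theta_m$ is real because $T_m^\dagger=T_m$. Its gradient is
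\[
\Theta'_{m,i}=-(\id\otimes\tau-\tau\otimes\id)\bigl(\ell_m'(T_m)\,p_m(L)\,d_i\bigr).
\]
These maps are bounded in operator norm and Lipschitz in $L^2$, uniformly in $m$, and the same bounds hold in any tracial algebra containing $\cN$. They converge uniformly in norm, and $\ell_m'(T_m)p_m(L)\to\Xi^{-1}$. This proves \eqref{ghostgrad}, the two bounds and the assertion on $P^n$.

If $X\in\cG$, then $L$ and $\Xi$ belong to the algebra spanned by the tensors $x\otimes y$ with $x\in\cN\cap\mathcal H_g$ and $y\in\cN\cap\mathcal H_{g^{-1}}$ for some $g$. For such a tensor, both partial traces of $(x\otimes y)d_i=xa_i\otimes y-x\otimes a_iy$ have degree $a_i$. Hence $\Theta'_m(X)\in\cG$, and the same holds in the limit.

Each $\Theta'_{m,i}(X)$ is a finite sum of terms $\tau(p(X))q(X)$, where $p,q$ are polynomials with coefficients in $\C\Gamma$. Thus $\nabla\Theta'_m(X)=H_m\nabla X$ for $X\in\cX\cap\cL^n$, where $(H_m)_{ij}$ is the corresponding sum of the terms $\tau(p(X))\partial_jq(X)$.

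To bound $H_m$, take a standard semicircular element $\mathbf s$ free from $\cN$, and a column $T$ of $\dagger$-invariant algebraic tensors. In the direction $T\#\mathbf s$, the scalars $\tau(p(X))$ have derivative zero. The derivative of $\Theta'_m$ in this direction is therefore $(H_mT)\#\mathbf s$. The map $T\mapsto T\#\mathbf s$ is an $L^2$ isometry, and these columns form a dense subspace of a real form of $L^2(\wh\cN)^n$. Since the second derivative of $\Theta_m$ is symmetric and uniformly bounded in $L^2$, we get $H_m=H_m^*$ and $\norm{H_m}\leq C$. Take for $\Theta''$ a weak$^*$ limit point of $(H_m)$, and use that the graph of $\nabla$ is weakly closed.
\end{proof}

\subsection{The forward--backward equation}

Put $\eps=(\sigma/\beta)^{1/2}$, and define on $\cX$
\[
\Psi(X)=\sigma\tau(V_0(X))+\eps^2\Theta(X),\qquad\text{so that}\qquad\eps^{-2}\Psi'=\DD V+\Theta' .
\]
By Lemma~\ref{BG}, the convex set
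\[
\cB=\{Y\in\cG\cap\cL^n:\Pi Y=Y,\ [Y]\leq\eps/\gamma\}
\]
is closed in $L^2$, and its elements satisfy $\norm{Y_i}\leq C\eps$. For admissible $b$ and $Y\in\cB$, we thus have $A(b)+Y\in\cX\cap\cG$. Set
\[
F_b(Y)=Y-\Pi\Psi'(A(b)+Y)\in\Pi\cG .
\]

\begin{proposition}\label{fixed}
For every admissible $b$, the map $F_b$ is $(1-\gamma)$-Lipschitz on $\cB$ for the $L^2$ norm, and there is a unique $Y=Y^b\in\cB$ with
\begin{equation}\label{FB}
Y=\eps\,\ee\#S_1+\int_0^1E_tF_b(Y)\,dt .
\end{equation}
Put $X=X^b=A(b)+Y^b$. There is a bounded adapted process $K_s=K_s^*\in M_n(\wh{\cN_s})$ such that
\begin{equation}\label{kernel}
\Pi\Psi'(X)=\eps\int_0^1K_s\#dS_s,\qquad\int_0^1\nabla_sX\,K_s\,ds=\eps\,\ee .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Contraction.}
At a point of $A(b)+\cB$, each entry of $\JJ\DD V_0-H$ is a sum of boundedly many elementary tensors of norm at most $C(\eta+\rho+\eps)$. Together with Lemma~\ref{ghost}, this gives
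\[
\norm{F_b(Y)-F_b(Y')-(\ee-\sigma\ee H\ee)\#(Y-Y')}_2\leq C(\eta+\rho+\eps)\norm{Y-Y'}_2 .
\]
By \eqref{module} and the chain rule, we also have $\nabla F_b(Y)=R\,\nabla Y$, where
\[
R=\ee\bigl(1-\sigma\JJ\DD V_0(A(b)+Y)-\eps^2\Theta''\bigr)\ee
\]
is self-adjoint and within distance $C(\eta+\rho+\eps)$ of $\ee-\sigma\ee H\ee$. We require $C(\eta+\rho+\eps)\leq\gamma$. Lemma~\ref{convex} then gives the Lipschitz bound and $\norm R\leq1-\gamma$.

The right-hand side of \eqref{FB} belongs to $\Pi\cG$. By \eqref{clark}, its derivative at time $s$ is $\eps\ee+\int_s^1E_t[R\nabla_sY]\,dt$, which has norm at most $\eps+(1-\gamma)\eps/\gamma=\eps/\gamma$. It therefore defines a strict $L^2$ contraction of $\cB$ into itself. From now on, $Y$ is its fixed point and $R$ is the matrix associated with $Y$.

\medskip
\noindent\emph{Step 2: The Riccati identity.}
On $M_n(\wh\cN)$, the map $\mathcal T_sG=\int_s^1E_t[RG]\,dt$ has norm at most $1-\gamma$. Let $G_s$ be the unique solution of
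\begin{equation}\label{Gs}
G_s=\ee+\mathcal T_sG_s .
\end{equation}
By uniqueness, $G_s=G_s\ee$, and $\nabla_sX=\nabla_sY=\eps G_s$ for almost every $s$. Put $\Sigma_s=E_s[RG_s]$. Substituting \eqref{Gs} for the first factor gives
\[
E_s[G_s^*RG_s]=\Sigma_s+\int_s^1E_s\bigl[E_t[RG_s]^*E_t[RG_s]\bigr]\,dt .
\]
Hence $\Sigma_s$ is self-adjoint.

For $s<s'$, let $Z=\ee+\int_s^{s'}E_t[RG_s]\,dt$. Then $Z=\ee Z\in M_n(\wh{\cN_{s'}})$ and $G_s=Z+\mathcal T_{s'}G_s$. The map $\mathcal T_{s'}$ commutes with right multiplication by $Z$, so $G_{s'}Z$ solves the same equation. Therefore $G_s=G_{s'}Z$, that is,
\[
G_s-G_{s'}=G_{s'}\int_s^{s'}E_t[RG_s]\,dt .
\]
Thus $s\mapsto G_s$ is Lipschitz in norm. By strong continuity of $E_t$, it is continuously differentiable in $L^2$, with $\frac d{ds}G_s=-G_s\Sigma_s$.

\medskip
\noindent\emph{Step 3: The kernel.}
Put $K_s=\ee-s\Sigma_s$. Then $G_sK_s=\frac d{ds}(sG_s)$ and $G_1=\ee$, which proves the second identity in \eqref{kernel}. By \eqref{clark} and \eqref{FB},
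\[
F_b(Y)=\eps\int_0^1\Sigma_s\#dS_s,\qquad Y=\eps\int_0^1\bigl(\ee+(1-s)\Sigma_s\bigr)\#dS_s .
\]
Since $\Pi\Psi'(X)=Y-F_b(Y)$, subtraction gives the first identity.
\end{proof}

\subsection{Removing the gauge}

By Lemmas~\ref{grading} and~\ref{ghost}, $\Psi'(X^b)\in\cG$. There is therefore a tuple $\lambda(b)\in Q_{sa}^n$ with
\[
E_0\Psi'_i(X^b)=\sigma\lambda_i(b)\,a_i .
\]
This residual force is the only obstruction to the Schwinger--Dyson equations.

\begin{proposition}\label{residual}
For every polynomial $p$ there is $C_p$ such that, for all $i$ and all admissible $b$, the tuple $X=X^b$ satisfies
\[
\bigl|\tau(p(X)\DD_iV(X))-\wh\tau(\partial_ip(X))\bigr|\leq C_p\,\beta\,\norm{\lambda(b)}_2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Two derivations.}
Let $\cA$ be the set of $f\in\cL$ for which there is a row $T=T\ee$ over $\wh\cN$ with $\nabla_sf=T\nabla_sX$ for almost every $s$. By \eqref{kernel}, $T=\eps^{-1}\int_0^1\nabla_sf\,K_s\,ds$. Hence $T$ is unique, and we denote it by $\partial^\ee f$. The same formula shows that $\cA_0=\cA\cap\cL_0$ is closed in $\cL_0$.

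The set $\cA$ is an algebra containing $P$ and the $X_i$, and $\partial^\ee$ is a derivation on it with $\partial^\ee P=0$ and $\partial^\ee X=\ee$. By \eqref{module}, $\cA_0$ is stable under the action of $\wh P$. Equations \eqref{duality} and \eqref{kernel} give
\begin{equation}\label{IBP}
\ip{q}{\Pi\Psi'(X)}=\eps^2\,\wh{\Tr}(\partial^\ee q),\qquad q\in\cA^n .
\end{equation}

We have $JD=1$, $J\ee=0$ and $d^*(1-DJ)=0$. The last identity implies $\ee(1-DJ)=1-DJ$. Consequently, the derivation
\[
\widetilde\partial f=(\partial^\ee f)(1-DJ)+(\ad f)J
\]
satisfies $\widetilde\partial X=1$ and $(\widetilde\partial f)D=\ad f$. In particular, $\widetilde\partial(p(X))=(\partial_ip(X))_i$. For $q\in\cA^n$, define
\[
\operatorname{res}(q)=\ip q{\DD V(X)}-\wh{\Tr}(\widetilde\partial q).
\]
We must estimate $\operatorname{res}(q)$ when $q$ has the single non-zero entry $p(X)$. By \eqref{ghostgrad},
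\begin{equation}\label{res}
\operatorname{res}(q)=\eps^{-2}\ip q{\Psi'(X)}-\wh{\Tr}\bigl((\partial^\ee q)(1-DJ)\bigr).
\end{equation}

\medskip
\noindent\emph{Step 2: Three kinds of vector fields.}
Suppose first that $q=\Pi q$. Then $\partial^\ee q=\ee\,\partial^\ee q$. Since $(1-DJ)\ee=\ee$, the last trace in \eqref{res} equals $\wh{\Tr}(\partial^\ee q)$. Thus $\operatorname{res}(q)=0$ by \eqref{IBP}.

Suppose next that $q_i=[X_i,h]$ with $h\in\cA$. Then $\widetilde\partial q_i=(\ad X_i)\widetilde\partial h-(\ad h)\widetilde\partial X_i$, so
\[
\wh{\Tr}(\widetilde\partial q)=\wh\tau\bigl((\widetilde\partial h)D\bigr)-n\wh\tau(\ad h)=(1-n)\wh\tau(\ad h)=0 .
\]
As $\sum_i[X_i,\DD_iV(X)]=0$, we again get $\operatorname{res}(q)=0$.

Finally, if $q\in P^n$, then \eqref{res} gives $\operatorname{res}(q)=\beta\sum_i\tau(q_i\lambda_i(b)a_i)$.

\medskip
\noindent\emph{Step 3: Decomposition.}
Given $q\in\cA^n$, we look for $h\in\cA_0$ such that $q'=(1-E_0)(q-[X,h])$ lies in the slice. This is the equation
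\[
h+L^{-1}\#\sum_{s\leq6}d_s\#(1-E_0)[X_s-a_s,h]=(L^{-1}d^*)\#(1-E_0)q .
\]
By the Leibniz rule and Lemma~\ref{BG}, the seminorm of $[X_s-a_s,h]$ is at most
\[
2\norm{X_s-a_s}\,[h]+2\norm h\,[X_s]\leq C(\rho+\eps)[h].
\]
For small $\rho$ and $\eps$, a Neumann series in $\cA_0$ gives a solution with $\norm h+[h]\leq C[q]$. Then $q=q'+[X,h]+q''$, where $q''=E_0(q-[X,h])\in P^n$. Step~2 yields
\[
|\operatorname{res}(q)|=|\operatorname{res}(q'')|\leq C\beta\bigl(\norm q_2+[q]\bigr)\norm{\lambda(b)}_2 .
\]
Both $\norm{p(X)}_2$ and $[p(X)]$ are bounded independently of $b$, which proves the proposition.
\end{proof}

\subsection{The variational argument}

Write $v_t^b=E_tF_b(Y^b)$ for the drift in \eqref{FB}, and define its cost by
\[
\cV(b)=\frac12\int_0^1\norm{v_t^b}_2^2\,dt-\frac12\norm{Y^b}_2^2+\Psi(X^b).
\]

\begin{lemma}\label{value}
For admissible $b$ and $b'$,
\begin{gather}
\bigl|\cV(b)-\sigma\tau(V_0(A(b)))\bigr|\leq C\eps,\label{value1}\\
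\cV(b')\leq\cV(b)+\sigma\ip{\lambda(b)}{b'-b}+C\norm{b'-b}_2^2 .\label{value2}
\end{gather}
Moreover, $\norm{\lambda(b)}_2\leq C$, and $b-\theta\lambda(b)$ is admissible for $0\leq\theta\leq1/44$.
\end{lemma}

\begin{proof}
Since $\Psi'(A(b))\in P^n$, we have $F_b(0)=0$. Thus $\norm{v_t^b}_2\leq\norm{Y^b}_2\leq C\eps$, and \eqref{value1} follows.

Let $\varphi(Y)=\Psi(A(b')+Y)-\frac12\norm Y_2^2$. Its gradient along $\cB$ is $-F_{b'}$, which is $1$-Lipschitz. The process $u_t=v_t^b-v_t^{b'}$ is adapted, and $Y^b-Y^{b'}=\int_0^1u_t\,dt$. Therefore
\begin{align*}
\varphi(Y^b)-\varphi(Y^{b'})
&\geq-\ip{F_{b'}(Y^{b'})}{Y^b-Y^{b'}}-\tfrac12\norm{Y^b-Y^{b'}}_2^2\\
&\geq-\int_0^1\bigl(\ip{v_t^{b'}}{u_t}+\tfrac12\norm{u_t}_2^2\bigr)dt
=\frac12\int_0^1\bigl(\norm{v_t^{b'}}_2^2-\norm{v_t^b}_2^2\bigr)dt .
\end{align*}
This says that $\cV(b')\leq\cV(b)+\Psi(A(b')+Y^b)-\Psi(A(b)+Y^b)$. Since $\Psi'$ is $C$-Lipschitz on $\cX$ and $A(b')-A(b)\in P^n$, we obtain \eqref{value2}.

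For $(s,j)\in\mathcal E$, we have $\norm{[A(b)_s,A(b)_j]}=\norm{[b_s-1,b_j]}\leq4\rho$. Also, $\norm{\lambda_i(b)-a_i\DD_iV_0(A(b))}\leq C\eps$. Hence, for a constant $C_0$ depending only on the relations,
\begin{align*}
\norm{\lambda_s(b)-w'(b_s)}&\leq C_0\kappa\rho+C\eps&&(s\leq6),\\
\norm{\lambda_j(b)-\eta w'(b_j)}&\leq C_0\kappa(\eta+\rho)+C\eps&&(j>6).
\end{align*}
We require $C_0\kappa\leq1$, $\rho\leq\eta$ and $C\eps\leq\rho$. The two errors are then at most $2\rho$ and $3\eta$, and $\lambda(b)$ is uniformly bounded.

On $[-2,2]$ we have $w''\leq44$, so $x-\theta w'(x)$ and $x-\theta\eta w'(x)$ are increasing there. Furthermore, $\pm w'(1\pm\rho)\geq3\rho$ and $\pm w'(\pm2)=24$. Functional calculus gives
\[
\norm{b_s-\theta w'(b_s)-1}\leq\rho-3\theta\rho,\qquad\norm{b_j-\theta\eta w'(b_j)}\leq2-24\theta\eta .
\]
These margins absorb the errors, which proves admissibility.
\end{proof}

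\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$ factor. By Theorem~\ref{thmCDI}, $\cP\bar\otimes\mathcal R$ embeds into a $\mathrm{II}_1$ factor $\pi(\Lambda)''$. We apply the preceding construction to $Q=M_3(\pi(\Lambda)'')$, which is generated by a solution $c$. Let $\mathcal U$ be the set of admissible $b$ with $\dist_2(b_z,\cO_c)\leq r_0$.

The tuple $b^\circ=(1,\ldots,1,c)$ lies in $\mathcal U$, and $V_0(A(b^\circ))=0$. By \eqref{value1}, $|\inf_{\mathcal U}\cV|\leq C\eps$. For a minimizing sequence $(b^m)$ in $\mathcal U$, the same estimate gives
\[
\sigma\eta\kappa\dfc(b_z^m)\leq2C\eps+o(1).
\]
We require $2C\eps<\sigma\eta\kappa\delta_0$. By Lemma~\ref{barrier}, $\dist_2(b_z^m,\cO_c)\leq r_0/2$ for large $m$. Lemma~\ref{value} then shows that $b^m-\theta\lambda(b^m)\in\mathcal U$ for a small fixed $\theta>0$, and that
\[
\inf_{\mathcal U}\cV\leq\cV(b^m)-\tfrac12\sigma\theta\norm{\lambda(b^m)}_2^2 .
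\]
Hence $\norm{\lambda(b^m)}_2\to0$.

Let $X=(X^{b^m})_m$ in the tracial ultrapower $\cN^\omega$. We have $\norm{X_i}\leq3$, and $X$ satisfies \eqref{SD} by Proposition~\ref{residual}. In particular, $M=W^*(X)$ is a $\mathrm{II}_1$ factor. For a suitable unitary $u\in Q^\omega$ and small $\eps$,
\[
\norm{X_z-ucu^*}_2\leq r_0/2+C\eps\leq r_0 .
\]
Lemma~\ref{intertwine} embeds $Q$, and thus $\cP\bar\otimes\mathcal R$, into some $M^t$. Choose an integer $l\geq1/t$ and a projection $f\in M_l(\mathcal R)$ with $(\Tr\otimes\tau)(f)=1/t$. Then $\cP\otimes f$ is a copy of $\cP$ in $fM_l(M^t)f\cong M$.

Every condition imposed on $\eps$ was an upper bound independent of $\cP$. The conclusion therefore holds for all $\beta$ above a fixed $\beta_0$.
\end{proof}

\section{Operator-algebraic consequences}\label{operator}

In this section, $V=\beta V_0$ is a fixed potential as in Theorem~\ref{main}.

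\subsection{Approximation properties and solidity}

\begin{corollary}\label{hereditary}
There is a free Gibbs realization $X$ for $V$ such that $M=W^*(X)$ does not embed into $\mathcal R^\omega$, is neither solid nor weakly exact, and has neither the Haagerup property nor the weak$^*$ completely bounded approximation property. In particular, $M$ embeds into no free group factor.
\end{corollary}

\begin{proof}
Each of the five properties passes to von Neumann subalgebras, and each fails for some separable tracial algebra. For embeddability this is the theorem of Ji--Natarajan--Vidick--Wright--Yuen \cite{MIP}. Solidity fails for $L(\mathbb F_2\times\mathbb F_2)$, weak exactness fails for the algebra of a non-exact group, and both approximation properties fail for $L(\mathrm{SL}_3(\mathbb Z))$; see \cite{BO}. Apply Theorem~\ref{main} to the tensor product of these algebras.
\end{proof}

Dabrowski proved that $\delta_0(X)=n$ for a Connes embeddable tuple with Lipschitz conjugate variables \cite[Corollary~25]{Dab14}. Under positive curvature, embeddability is automatic \cite{Diez}. The corollary shows that it cannot be omitted in general.

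\begin{corollary}
No separable $\mathrm{II}_1$ factor contains the algebras of all free Gibbs laws for $V$. These algebras form uncountably many isomorphism classes.
\end{corollary}

\begin{proof}
Such a factor would contain every separable $\mathrm{II}_1$ factor, contrary to Ozawa's theorem \cite{Ozawa}. If there were countably many classes, the tensor product of representatives would be such a factor.
\end{proof}

\subsection{The free Laplacian}

\begin{corollary}
Let $M$ be as in Corollary~\ref{hereditary}. For every finite self-adjoint generating tuple of $M$ with closable free difference quotients, the free Laplacian $\Delta=\partial^*\bar\partial$ has non-empty essential spectrum, and no $e^{-t\Delta}$ is compact. This applies in particular to $X$, whose conjugate variables are cubic polynomials.
\end{corollary}

\begin{proof}
Otherwise, $e^{-t\Delta}$ would be compact for all $t>0$. These maps are unital, completely positive and trace-preserving \cite{CS}, and they converge strongly to the identity as $t\to0$. Then $M$ would have the Haagerup property.
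\end{proof}

\begin{remark}
In one variable, compactness can fail for a simpler reason, which depends on the generator. The critical potential $x^4/4-x^2$ has equilibrium measure $d\mu=(2\pi)^{-1}x^2\sqrt{4-x^2}\,dx$ \cite{BI}. Let $f\neq0$ be smooth and supported in $[1,2]$, and put $f_r(x)=f(x/r)$ for small $r>0$. Then $\norm{f_r}_2^2\asymp r^3$. For $x\in[r,2r]$, we have $|f_r(x)-f_r(y)|/|x-y|\leq C_f/|y|$. Since $\int y^{-2}d\mu<\infty$, this gives $\norm{\bar\partial f_r}_2^2=O(r^3)$. Taking $r=4^{-l}$ and normalizing, we obtain an orthonormal sequence of bounded energy. Here a semicircular generator of the same algebra restores compactness.
\end{remark}

\section{Some consequences for random matrices}\label{matrices}

\subsection{Loop equations and positivity}

We write $\tr$ for the normalized trace on matrices.

\begin{corollary}
For every $R\geq3$, there are a self-adjoint polynomial $p$ and a free Gibbs realization $X$ for $V$, with $\norm{X_i}\leq3$, such that $\tau(p(X))<0$, whereas $\tr p(Y)\geq0$ for all tuples of Hermitian matrices $Y$, of any size, with $\norm{Y_i}\leq R$.
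\end{corollary}

\begin{proof}
The closure of the set of laws of such matrix tuples is convex, by taking direct sums. It does not contain the law of Corollary~\ref{hereditary}. Apply the Hahn--Banach theorem.
\end{proof}

Thus some linear inequality on moments is valid for all matrix limits with norm bound $R$, but cannot be derived from positivity, that bound and the full set of loop equations.

\subsection{Property (T) in a potential well}

A non-embeddable law cannot come from matrices, but property (T) subfactors can. Since $\Lambda$ is infinite and residually finite, it has infinitely many inequivalent finite-dimensional irreducible unitary representations. By property (T), there are only finitely many in each dimension \cite{Wang}. We may therefore fix solutions $c^m$ generating $M_{N_m}(\C)$, with $N_m\to\infty$.

When choosing $\kappa$, we may also require that the absolute values of all coefficients of $\kappa\DD(\sum_\alpha r_\alpha^*r_\alpha)$ have sum at most $1/2$. We assume this from now on.

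\begin{theorem}\label{well}
There are $\delta,\beta_1>0$ such that the following holds for every $\beta\geq\beta_1$ and every self-adjoint polynomial $U$ of degree four sufficiently close to $V_0$. Let $\Omega_m$ be the connected component of
\[
\{X\in M_{N_m}(\C)_{sa}^n:\tr U(X)<\delta\}
\]
containing $(1,\ldots,1,c^m)$. Let $X^m$ be random with density proportional to $e^{-\beta N_m^2\tr U}$ on $\Omega_m$. Then the empirical laws $p\mapsto\tr p(X^m)$ are tight for the topology of convergence of moments. Each limit in distribution along a subsequence is almost surely a free Gibbs law for $\beta U$ whose von Neumann algebra contains a $\mathrm{II}_1$ factor with property (T).
\end{theorem}

\begin{proof}
Write $N=N_m$ and $M_l=\sum_i\tr X_i^{2l}$. Steps~2 and~3 follow the approach of Guionnet and Maurel-Segala to unrestricted models \cite{GM}. In this proof, constants may also depend on $\eta$ and, after Step~1, on $\beta$.

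\medskip
\noindent\emph{Step 1: The boundary of the well is negligible.}
Put $\delta=\eta\kappa\delta_0/4$. Since $w(x)\geq x^4/2-1$, we have $M_2\leq C(1+\tr V_0)$. By H\"older's inequality, every $U$ close enough to $V_0$ satisfies
\[
|\tr U-\tr V_0|\leq\tfrac12\tr V_0+\delta/8 .
\]
On $\Omega_m$, it follows that $M_2\leq C$ and $\dfc(X_z)\leq\delta_0$. Lemma~\ref{barrier} and connectedness give
\begin{equation}\label{tube}
\dist_2(X_z,\cO_{c^m})\leq r_0/2,\qquad X\in\Omega_m .
\end{equation}
The set $\Omega_m$ lies in an $L^2$ ball of fixed radius. It contains an operator-norm ball of fixed radius, centred at $(1,\ldots,1,c^m)$, on which $\tr U\leq\delta/4$. The ratio of the volumes of these balls is at most $e^{CN^2}$, as one sees by comparison with the Gaussian unitary ensemble. Thus, for large $\beta$,
\begin{equation}\label{boundary}
\mathbb P(\tr U\geq\delta/2)\leq e^{(C-\beta\delta/4)N^2}\leq e^{-N^2}.
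\end{equation}

\medskip
\noindent\emph{Step 2: Integration by parts.}
For self-adjoint $p$, put $\varrho_{i,p}=\beta\tr(p\,\DD_iU)-(\tr\otimes\tr)(\partial_ip)$. The vector field with $p(X)$ in position $i$ has divergence $N^2(\tr\otimes\tr)(\partial_ip)$. Multiply it by a polynomial $\phi$ in the traces, and by a smooth function of $\tr U$ which equals $1$ below $\delta/2$ and $0$ above $3\delta/4$. We can then integrate by parts on $\Omega_m$. There $\norm{X_i}\leq C\sqrt N$, so \eqref{boundary} makes the terms coming from the cutoff negligible. We obtain
\begin{equation}\label{finiteSD}
\mathbb E[\phi\,\varrho_{i,p}]=N^{-2}\,\mathbb E[\phi_{i,p}]+o(1),
\end{equation}
where $\phi_{i,p}$, the derivative of $\phi$ along the field, is again a polynomial in the traces.

\medskip
\noindent\emph{Step 3: Moment bounds.}
Let $\nu_i=1$ for $i\leq6$ and $\nu_i=\eta$ for $i>6$. For $l\geq1$, consider $\sum_i\nu_i^{-1}\tr(X_i^{2l-1}\DD_iU)$. The terms $w(x_i)$ contribute $4M_{l+1}-4M_l$. The commutator terms are non-negative: in a basis where $x$ is diagonal,
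\[
\tr\bigl(x^{2l-1}[y,[y,x]]\bigr)=\frac1N\sum_{u,v}|y_{uv}|^2(x_u^{2l-1}-x_v^{2l-1})(x_u-x_v)\geq0 .
\]
Each monomial of degree at most $2l+2$ has trace bounded in absolute value by $1+M_{l+1}$. By the choice of $\kappa$, and for $U$ close to $V_0$, the remaining terms therefore contribute at least $-1-M_{l+1}$. Hence
\begin{equation}\label{moments}
3M_{l+1}\leq1+4M_l+\sum_i\frac1{\beta\nu_i}\Bigl(\varrho_{i,x_i^{2l-1}}+\sum_{u+v=2l-2}\tr X_i^u\,\tr X_i^v\Bigr).
\end{equation}
Take expectations, and use \eqref{finiteSD} with $\phi=1$ together with $|\tr X_i^u\tr X_i^v|\leq\tr X_i^{2l-2}$. Induction gives $\sup_m\mathbb E M_l<\infty$ for each $l$, which proves tightness. Taking $\phi=\varrho_{i,p}$ now gives $\mathbb E\varrho_{i,p}^2\to0$.

Let $\mu$ belong to the support of a limit distribution. It is a unital positive tracial functional satisfying the Schwinger--Dyson equations. Put $\mu_l=1+\sum_i\mu(x_i^{2l})$, so that $|\mu(x_i^u)|\leq\mu_l$ whenever $u\leq2l$. Then \eqref{moments} gives $\mu_{l+1}\leq C\sum_{u+v=l}\mu_u\mu_v$, with $C$ independent of $l$. Comparison with the Catalan recursion shows that $\mu_l$ grows at most exponentially. Thus $\mu$ is the law of a tuple bounded in norm by some $R$, and it is a free Gibbs law.

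\medskip
\noindent\emph{Step 4: Rigidity.}
Along a subsequence, $\mu$ is the limit of the laws of points of $\Omega_m$. Truncating their eigenvalues at $\pm(R+1)$ changes these points by $o(1)$ in every $L^q$, $q<\infty$. We thus realize $\mu$ by a tuple $X$ in a $\mathrm{II}_1$ factor $\prod_\omega M_{N_m}(\C)$. By \eqref{tube}, $X_z$ is within distance $r_0/2$ of a solution $c$ represented by conjugates of the $c^m$.

As in Lemma~\ref{barrier}, only scalars commute with $c$. Hence $Q=W^*(c)$ is a $\mathrm{II}_1$ factor. It has property (T), because it is generated by a representation of $\widetilde\Lambda$ \cite{CJ}. By Lemma~\ref{intertwine}, $W^*(X)$ contains an amplification of $Q$, which also has property (T).
\end{proof}

\subsection{Further questions}

The wells in Theorem~\ref{well} need not carry most of the mass of the unrestricted Gibbs measure, and our argument does not compare their free energies with those of other wells. The following question therefore remains open.

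\begin{question}
Is there a confining polynomial potential whose unrestricted matrix model has a limit law without the Haagerup property?
\end{question}

We have also made no attempt to minimize the number of variables. Our grading uses six of them for $\Gamma$ alone.

\begin{question}
Does Theorem~\ref{main} hold for a polynomial in two variables, possibly of higher degree?
\end{question}

\end{document}
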